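\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] {#1} \end{enumerate}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title{$p$-adic Lie groups of type I}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which compactly generated $p$-adic Lie groups are of type I. Such a group has
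type I precisely when its discrete quotients are virtually abelian, its contraction groups
centralize the kernel of the adjoint representation in two steps, and the orbits of a certain
coadjoint action are locally closed. No linearity or solvability is assumed.

The main new tool is a characterization of type I $C^*$-algebras by the growth of words.
It yields an obstruction to type I for all totally disconnected groups, in terms of double
cosets. For $p$-adic Lie groups this obstruction forces the subgroup generated by the
contraction groups to come from an algebraic group.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
\noindent
The unitary representations of a locally compact group can be classified, and decomposed
uniquely into irreducible ones, when the group has type I. Two classical theorems decide this
property for a whole class of groups. Thoma \cite{Tho} showed that a countable discrete group
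has type I if and only if it is virtually abelian. Auslander and Kostant \cite{AuKo} showed that
a simply connected solvable real Lie group has type I if and only if its coadjoint orbits are
locally closed and satisfy a rationality condition.

Over non-archimedean fields, most known results concern algebraic groups. Bernstein \cite{Ber}
proved that reductive groups have type I. Solleveld \cite{Sol} extended this to quasi-reductive
groups, by constructing Cartan and Iwahori decompositions for them. Bekka and Echterhoff
\cite{BeEc} treated all algebraic groups in characteristic zero, whose duals had been analysed
by Duflo \cite{Duf}. Beyond algebraic groups there are criteria for two-step nilpotent groups
\cite{CaCa} and for non-amenable groups acting minimally on trees \cite{CKM,HoMo}.

The arguments of \cite{Ber,Sol} lead from algebraic structure to type I. Here we show that for
Lie groups over $p$-adic fields one can also go back, and we obtain a complete criterion.\\

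Let $G$ be a $p$-adic Lie group and let $Q$ be the kernel of its adjoint representation.
For $g \in G$ put
\[
\con (g) = \{ x \in G : g^n x g^{-n} \to 1 \text{ as } n \to \infty \} .
\]
The closed subgroup $N$ generated by all the groups $\con (g)$ is called the Tits core of $G$
\cite{CRW}. In general it is far from algebraic. For instance, it can contain free groups or
lamp groups as discrete normal subgroups.

\begin{thmintro}\label{thm:A} (see Theorem \ref{thm:main}) \\
A compactly generated $p$-adic Lie group $G$ has type I if and only if
\begin{enumerate}[\textup{(}i\textup{)}]
\item every discrete quotient of $G$ is virtually abelian,
\item $[[Q,N],N] = 1$,
\item all $G$-orbits in $\tilde{\mf n}^*$ are locally closed.
\end{enumerate}
\end{thmintro}

Condition (iii) makes sense as soon as (i) and (ii) hold. Namely, then $N$ is the quotient of a
finite cover $\tilde N$ of an algebraic group by a compact central subgroup, and $G$ acts on
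the Lie algebra $\tilde{\mf n}$ of $\tilde N$ (Proposition \ref{prop:cover}). When $G$ is linear,
(ii) is automatic and $\tilde{\mf n}$ is the Lie algebra of $N$. In contrast with \cite{AuKo},
no rationality condition appears.

Benoist and Quint \cite{BeQu} compared $p$-adic Lie groups with algebraic groups under the
hypothesis that one-parameter subgroups are determined by their derivatives. That can fail in
groups of type I, see Example \ref{ex:1}.b. Our replacement for it is the following result,
which does not need compact generation.

\begin{thmintro}\label{thm:B} (see Theorem \ref{thm:central}) \\
In a $p$-adic Lie group of type I, the Tits core $N$ centralizes every discrete normal subgroup,
and $[Q,N]$ is discrete.
\end{thmintro}

Mackey theory does not reach this statement, because nothing is known beforehand about the dual
of the discrete subgroup. We use double cosets instead. In \cite{Ber,Sol} an Iwahori
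decomposition provides a semigroup of double cosets in the Hecke algebra, and type I is deduced
from the commutativity of that semigroup. It turns out that type I forces every such semigroup
to be small.

\begin{thmintro}\label{thm:C} (see Corollary \ref{cor:cosets}) \\
Let $G$ be a totally disconnected locally compact group of type I, with a compact open subgroup
$K$. Let $\Sigma \subset G$ be a semigroup with $KxKyK = KxyK$ for all $x,y \in \Sigma$. For
finite $S \subset \Sigma$, the number of $K$-double cosets that meet $S^n$ grows
subexponentially in $n$.
\end{thmintro}

This is a special case of a statement about arbitrary $C^*$-algebras.

\begin{thmintro}\label{thm:D} (see Theorem \ref{thm:words}) \\
A $C^*$-algebra has type I if and only if, for every finite subset $S$ and every $c > 0$, the
products of $n$ elements of $S$ lie within distance $c^n$ of a linear subspace of dimension at
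most $e^{o(n)}$.
\end{thmintro}

Earlier characterizations of type I, by Brown \cite{Bro} and by Kerr and Li \cite{KeLi}, use the
entropy of inner automorphisms. For us the exponential accuracy is essential, since a double
coset of length $n$ is exponentially small in the regular representation. The proof combines
two older ideas: matrix algebras have polynomial growth because matrix entries commute, and a
submultiplicative invariant can be followed through a transfinite chain of ideals. The latter
was used for the joint spectral radius by Shulman and Turovskii \cite{ShTu}.\\

Theorems \ref{thm:C} and \ref{thm:D} are proved in Section \ref{sec:words}, and the structure
theory in Section \ref{sec:structure}. Section \ref{sec:orbits} deals with condition (iii).
Its first paragraph is an adaptation of Duflo's induction.

Theorem \ref{thm:C} applies in any characteristic, but we do not obtain a classification for Lie
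groups over local function fields. Nor do we obtain one for groups that are not compactly
generated.

\section{Notations and preliminaries}

Locally compact groups are second countable and their representations are unitary. We write
$\hat G$ for the unitary dual, $G_x$ for a stabilizer, $\T$ for the circle group and
$\mu \subset \T$ for the group of roots of unity. Gothic letters denote Lie algebras. Algebraic
groups are linear and defined over $\Q_p$, and ``unipotent group'' means the group of
$\Q_p$-points of a unipotent algebraic group. A one-parameter subgroup of $G$ is a continuous
homomorphism $\Q_p \to G$, which need not be injective.

The type I property passes to quotients and to open subgroups, and from an open subgroup of
finite index to the whole group \cite[\S 6.E]{BeHa}. We use Mackey's normal subgroup analysis
\cite{Mac} in the form of \cite{Gre}. In particular, $G$ has type I if it has a closed normal
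subgroup $N$ of type I such that the orbits in $\hat N$ are locally closed and, for each
$\pi \in \hat N$, the Mackey extension of $G_\pi / N$ by $\T$ has type I. A locally closed orbit
in the dual of a type I group is homeomorphic to the corresponding homogeneous space \cite{Gli}.

Let $G$ be a $p$-adic Lie group, that is, a Lie group over $\Q_p$. This includes Lie groups over
finite extensions of $\Q_p$. For a lattice $\mf k \subset \mf g$ which has been multiplied by a
high enough power of $p$, the set $K = \exp (\mf k)$ is a torsion-free compact open subgroup and
\begin{equation}\label{eq:log}
\log (h k h^{-1}) = \Ad (h) \log k \quad \text{whenever } h \in G \text{ and } k, hkh^{-1} \in K .
\end{equation}
A subgroup of $G$ is discrete if and only if it meets $K$ trivially. Hence torsion subgroups are
discrete, and $G$ has a maximal discrete normal subgroup. The elements of $Q = \ker \Ad$ are
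those with an open centralizer.

We collect the known results that we need.

\begin{thm}\label{thm:Lie}
Let $G$ be a $p$-adic Lie group and $g \in G$. Write $\mf g = \mf g^- \oplus \mf g^+$, where the
eigenvalues of $\Ad (g)$ have absolute value $<1$ on $\mf g^-$ and $\geq 1$ on $\mf g^+$.
\enuma{
\item The group $\con (g)$ is closed, and it is isomorphic to a unipotent group with Lie algebra
$\mf g^-$ \cite{Wan}.
\item Take lattices $\mf k^\pm \subset \mf g^\pm$ that are stable under $\Ad (g)^{\mp 1}$, and
multiply them by the same high power of $p$. Then $K^\pm = \exp (\mf k^\pm)$ and
$K = \exp (\mf k^- \oplus \mf k^+)$ are groups with
\[
K = K^- K^+ , \qquad g K^- g^{-1} \subset K^- , \qquad g^{-1} K^+ g \subset K^+ ,
\]
see \cite{Glo}. We call $K$ adapted to $g$.
\item If $G$ is compactly generated and all eigenvalues of all elements of $\Ad (G)$ have
absolute value $1$, then $G$ has arbitrarily small compact open normal subgroups \cite{GlWi,Par}.
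}
\end{thm}

\begin{thm}\label{thm:alg}
Let $\mc S$ stand for a simply connected semisimple group without anisotropic factors.
\enuma{
\item One-parameter subgroups of $GL_n (\Q_p)$ have the form $t \mapsto \exp (tX)$ with $X$
nilpotent. A group generated by such subgroups is closed, and equals $U \rtimes S$ with $U$ its
unipotent radical and $S$ the quotient of some $\mc S (\Q_p)$ by a finite central subgroup
\cite{BeQu}.
\item The group $\mc S (\Q_p)$ is perfect and is generated by finitely many one-parameter
subgroups \cite[\S 7.2]{PlRa}. It has a universal topological central extension $\tilde S$, which
is perfect and has finite kernel \cite{Moo,PrRa}.
\item For an action of an algebraic group $\mc E$, the $\Q_p$-points of an orbit form finitely
many $\mc E (\Q_p)$-orbits, each of them open and closed in that set \cite[\S 3.1, \S 6.4]{PlRa}.
\item A finite central extension of a unipotent group splits uniquely \cite[Chapitre II]{Duf}.
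A finite central extension of the group of $\Q_p$-points of a reductive group is liminal
\cite{Ber,BeEc}.
}
\end{thm}

By a standard group we mean $\tilde N = U \rtimes \tilde S$, where $U$ is a unipotent group on
which $\mc S$ acts algebraically. It is generated by one-parameter subgroups, and these are
determined by their derivatives. The group $\Aut (\tilde{\mf n})$ acts continuously on $\tilde N$,
because it does so on $U \rtimes \mc S (\Q_p)$ and on $\tilde S$.

\begin{lem}\label{lem:proper}
Let $\phi$ be a continuous homomorphism from a unipotent group $U$ to a $p$-adic Lie group.
If $\ker \phi$ contains no nontrivial one-parameter subgroup, then $\phi$ is proper and
$\ker \phi$ is central.
\end{lem}
\begin{proof}
The logarithm of a closed subgroup of $U$ is stable under multiplication by $\Z_p$, so it is
bounded or contains a line. For $K$ compact open, every one-parameter subgroup of $\phi^{-1}(K)$
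lies in $\ker \phi$, since $\Q_p$ is divisible. Hence $\phi^{-1}(K)$ is compact. For
$z \in \ker \phi$ the map $u \mapsto u z u^{-1}$ is then a bounded polynomial, so it is constant.
\end{proof}

\begin{lem}\label{lem:L}
Let $R$ be a nilpotent $p$-adic Lie group and $\mc L (R)$ the set of its one-parameter subgroups.
\enuma{
\item $\mc L (R)$ is, functorially in $R$, a nilpotent Lie algebra over $\Q_p$, possibly of
infinite dimension. The map $\exp (tX) \mapsto X(t)$ is a homomorphism from the
Campbell--Hausdorff group $\exp \mc L (R)$ to $R$. On the group of each finite dimensional
subalgebra it is continuous and proper, with central kernel.
\item The subspace $\mc L_0 (R)$ of elements with derivative zero is central and has finite
codimension. Consequently $[\mc L (R), \mc L (R)]$ has finite dimension.
}
\end{lem}
\begin{proof}
(a) Let $X_1, \ldots, X_m \in \mc L (R)$ and let $\mc F$ be the free nilpotent $\Q$-group on $m$
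generators, of the same class as $R$. The graded Lie ring of the free nilpotent product of $m$
copies of $\Q$ is generated by $\Q^m$, so it is a quotient of the free nilpotent Lie
$\Q$-algebra. It follows that this product equals $\mc F (\Q)$. Thus the $X_i$ define a
homomorphism $\mc F (\Q) \to R$.

Products of commutators $[X_{i_1}(t), X_{i_2}(1), \ldots, X_{i_r}(1)]$, one for each element of a
basis of brackets, give polynomial coordinates on $\mc F$. The same words extend our
homomorphism continuously to $\mc F (\Q_p)$. Divide by the algebraic subgroup generated by the
one-parameter subgroups of the kernel. Lemma \ref{lem:proper} applies to the quotient. Its Lie
algebra injects into $\mc L (R)$, because $\exp (tX) \exp (-tY)$ is bounded only if $X = Y$.
These Lie algebras are compatible with adding generators, and $\mc L (R)$ is their union.

(b) The derivative is a linear map to $\mf r$. If it vanishes on $X$, then $\exp (tX)$ lies in
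the kernel for small $t$, so $X$ is central by part (a).
\end{proof}

\section{Growth of words}
\label{sec:words}

\subsection{Words in $C^*$-algebras} \

For a finite subset $S$ of a $C^*$-algebra $A$, let $d_n (S,\delta)$ be the least dimension of a
linear subspace that comes within distance $\delta$ of every product of $n$ elements of $S$.
Lower bounds come from orthogonality. Suppose that, in some representation, $r$ of these
products send a unit vector to mutually orthogonal vectors of norm at least $2 \delta$. Then
\begin{equation}\label{eq:orth}
d_n (S,\delta) \geq 3r/4 ,
\end{equation}
as one sees from the trace of the orthogonal projection onto an approximating subspace.

\begin{thm}\label{thm:words}
A $C^*$-algebra $A$ has type I if and only if
\[
\limsup\nolimits_{n \to \infty} d_n (S,c^n)^{1/n} \leq 1
\]
for every finite $S \subset A$ and every $c > 0$.
\end{thm}
\begin{proof}
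If $A$ does not have type I, then a subalgebra of $A$ surjects onto the Cuntz algebra $\mc O_2$,
by Glimm's theorem \cite[\S 6.7]{Ped} and \cite{Bla}. Let $S$ consist of lifts of the two
generating isometries. Pull back a state of $\mc O_2$ and extend it to $A$. The $2^n$ products
send the GNS vector to orthonormal vectors, so the condition fails by \eqref{eq:orth}.

Now let $A$ have type I. We may assume that $S$ consists of contractions and that $c < 1$.

\emph{Step 1: a submultiplicative invariant.} Fix $0 < s \leq 1/2$. For a map $T$ from a finite
set $W$ to $A$, put $\norm{T} = \max_w \norm{T(w)}$ and $\rk T = \dim \mathrm{span}\, T(W)$. Define
\[
\nu (T) = \inf \Big\{ \sum\nolimits_i \norm{T_i}^s : T = \sum\nolimits_i T_i ,\ \rk T_i \leq 1 \Big\} .
\]
We multiply maps by $(TT')(w,w') = T(w) T'(w')$. Then $\nu$ is subadditive and submultiplicative,
and
\begin{equation}\label{eq:nu}
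\norm{T}^s \leq \nu (T) \leq \rk (T) \norm{T}^s .
\end{equation}
The upper bound follows from an Auerbach basis of the span of $T(W)$. In particular $\nu$ is
continuous.

From now on $T : S \to A$ is the inclusion. For a closed ideal $I$, the value of $\nu$ on the
image of $T^n$ in $A/I$ is
\[
\nu_I (T^n) = \inf \{ \nu (T^n - P) : P \text{ takes values in } I \} .
\]
Put $\theta (I) = \inf_n \nu_I (T^n)^{1/n} = \lim_n \nu_I (T^n)^{1/n}$ and $\theta = \theta (0)$.
We claim that $\theta \leq 1$.

Suppose not. If $I$ is the closed union of a chain of ideals $I_\alpha$, then
$\theta (I) = \inf_\alpha \theta (I_\alpha)$. By Zorn's lemma there is an ideal that is maximal
with $\theta (I) = \theta$. After dividing it out we have $A \neq 0$, and $\theta (J) < \theta$
for every nonzero closed ideal $J$.

\emph{Step 2: splitting off terms of bounded rank.} Let $J_0$ be the ideal of those $x \in A$ for
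which the rank of $\pi (x)$ is bounded over all irreducible representations $\pi$. It is nonzero,
since $A$ contains a nonzero abelian element \cite[\S 6.1]{Ped}. Choose $\theta_1$ with
$\max (1, \theta (\overline{J_0})) < \theta_1 < \theta$. For some $n$ and $d \geq 1$ we can write
\[
T^n = R + P , \qquad \nu (R) \leq \theta_1^n ,
\]
where all values of $P$ have rank at most $d$ in all irreducible representations.

Let $L \geq 1$ and let $W$ be the set of sequences of length $nL$ in $S$. Put
$\Theta = \theta_1^{nL}$, $R_L = R^L$ and
\[
P_L = T^{nL} - R_L = \sum\nolimits_{i=0}^{L-1} R^i P \, T^{n(L-1-i)} .
\]
Then $\nu (R_L) \leq \Theta$ and $\norm{P_L}^s \leq 2 \Theta$. For each irreducible $\pi$ and each
$w \in W$ we choose vectors such that
\begin{equation}\label{eq:rank}
\pi (P_L (w)) = \sum\nolimits_{\alpha = 1}^{Ld} \xi_\alpha (w) \, \eta_\alpha (w)^* .
\end{equation}

\emph{Step 3: estimating high powers.} Expand $T^{nLk} = (R_L + P_L)^k = \sum_X T_X$. Here $X$ runs
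over the subsets of $\{1,\ldots,k\}$, and $T_X$ has the factor $P_L$ exactly at the positions in
$X$. Fix $t \geq 1$, and break $X$ into clusters at every gap that is larger than $t$. There are
at most $k/t + 1$ clusters, and each spans an interval of positions.

At every position outside these intervals we write $R_L$ as a sum of maps of rank one with
$\sum \norm{\cdot}^s \leq 2 \Theta$. At every endpoint of an interval we write $P_L$ as a sum of
$|W|$ maps, each supported at one point. This expresses $T_X$ as a sum of maps $T'$ with
\begin{equation}\label{eq:sum}
\sum \norm{T'}^s \leq (2 \Theta)^k \, |W|^{2 (k/t + 1)} .
\end{equation}
In each $T'$, the factors at the outside positions and at the endpoints are fixed elements of $A$
times scalar functions. Let $\varphi : W^k \to \mathbb C$ be the product of these functions.

Substitute \eqref{eq:rank} in $\pi (T'(w))$. Between two consecutive elements of a cluster this
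produces a scalar
\begin{equation}\label{eq:scalars}
\eta_\beta (v_0)^* \, \pi \big( R_L (v_1) \cdots R_L (v_{r-1}) \big) \, \xi_{\beta'}(v_r) ,
\qquad 1 \leq r \leq t ,\ v_i \in W .
\end{equation}
The number $B$ of labels $(\beta, \beta', v_0, \ldots, v_r)$ depends neither on $k$ nor on $\pi$.
We obtain
\[
\pi (T'(w)) = \sum\nolimits_{\alpha \in \{1,\ldots,Ld\}^X} \varphi (w) \, M_\alpha (w) \, Y_\alpha ,
\]
where the operators $Y_\alpha$ do not depend on $w$, and $M_\alpha (w)$ is a monomial of degree at
most $k$ in the scalars \eqref{eq:scalars}. Which monomial it is does not depend on $\pi$.

Regard the scalars as commuting indeterminates. Then the tuples
$(\varphi (w) M_\alpha (w))_\alpha$ lie in a vector space of dimension at most $(Ld)^k (k+1)^B$.
Every linear relation between them holds between the $\pi (T'(w))$ for all $\pi$, hence between
the $T'(w)$. Thus $\rk T' \leq (Ld)^k (k+1)^B$. With \eqref{eq:nu} and \eqref{eq:sum} we get
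\[
\nu (T^{nLk}) \leq (4 L d \, \Theta)^k \, |W|^{2(k/t+1)} (k+1)^B .
\]
Take $k$-th roots, let $k \to \infty$ and then $t \to \infty$. This gives
$\theta^{nL} \leq 4 L d \, \theta_1^{nL}$, which is false for large $L$. The claim is proved.

\emph{Step 4: conclusion.} We can now write $T^n = \sum_i T_i$ with $\rk T_i \leq 1$ and
$\sum_i \norm{T_i}^s \leq e^{o(n)}$. At most $e^{o(n)} c^{-4sn}$ of the $T_i$ have norm at least
$c^{4n}$. The sum of the others has norm at most $e^{o(n)} c^{4n(1-s)}$, which is below $c^n$ for
large $n$. Hence $\limsup_n d_n (S,c^n)^{1/n} \leq c^{-4s}$. Finally let $s \to 0$.
\end{proof}

\subsection{Semigroups of double cosets} \

\begin{cor}\label{cor:cosets}
Let $G$ be a totally disconnected locally compact group of type I and $K$ a compact open subgroup.
Let $\Sigma \subset G$ be a semigroup with $KxKyK = KxyK$ for $x,y \in \Sigma$. For every finite
$S \subset \Sigma$ we have $|K \backslash K S^n K / K| \leq e^{o(n)}$.
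\end{cor}
\begin{proof}
Let $a_x \in C^*(G)$ be the unique $K$-biinvariant probability measure on $KxK$. The hypothesis
gives $a_x a_y = a_{xy}$ for $x,y \in \Sigma$. In $\ell^2 (G/K)$ the vector $a_x \delta_K$ is
supported on $KxK/K$ and has norm $|KxK/K|^{-1/2}$. For $x \in S^n$ this norm is at least
$\Delta^{-n/2}$, where $\Delta = \max_{y \in S} |KyK/K|$. Now combine \eqref{eq:orth} with Theorem
\ref{thm:words}, for $c = \Delta^{-1/2}/2$.
\end{proof}

\section{The structure of the Tits core}
\label{sec:structure}

In this section $G$ is a $p$-adic Lie group with Tits core $N$, and $Q = \ker \Ad$.

\subsection{The kernel of the adjoint representation} \

Fix $g \in G$ and a subgroup $K_0$ adapted to $g$. We only consider the adapted subgroups
$K = \exp (\mf k)$ that are obtained from $K_0$ by rescaling the lattice. The number
\[
\Delta = \max\nolimits_\pm \, [K : K \cap g^{\pm 1} K g^{\mp 1}]
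\]
is the same for all of them. Put $K_{(n)} = K \cap g^n K g^{-n}$. It has index at most $\Delta^n$
both in $K$ and in $g^n K g^{-n}$. Looking at the components in $\mf k^\pm$ we find, for $k \in K$:
\begin{equation}\label{eq:convex}
\Ad (g)^{-n} \log k \in \mf k \quad \Longrightarrow \quad k \in g^j K g^{-j}
\text{ for } 0 \leq j \leq n .
\end{equation}

Let $V \subset \con (g)$ be a closed subgroup normalized by $g$, and let $H \subset Q$ be a closed
normal subgroup of $G$. For $i \in \Z$ put
\[
V_i = g^i (V \cap K_0) g^{-i} , \qquad H_i = Z_H (V_i) .
\]
As $V \cap K_0 = V \cap K_0^-$, the $V_i$ shrink to $1$ for $i \to \infty$ and exhaust $V$ for
$i \to -\infty$. Hence the $H_i$ increase, and
\begin{equation}\label{eq:filtration}
g H_i g^{-1} = H_{i+1} , \qquad \bigcup\nolimits_i H_i = H , \qquad \bigcap\nolimits_i H_i = Z_H (V) .
\end{equation}
The words in the next proof are the ones that produce free semigroups in solvable groups
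\cite{Ros}.

\begin{lem}\label{lem:index}
Suppose that $G$ has type I.
\enuma{
\item $[H_0 : H_{-1}] \leq \Delta^2$.
\item If $H$ is discrete, then $H_0 = H_{-1}$.
}
\end{lem}
\begin{proof}
Let $Z \subset H_0$ consist of $m$ elements $z$ with distinct cosets $H_{-1} z$. Choose
$K \subset K_0$ so small that it centralizes $Z$. The semigroup
\[
\Sigma = \{ x \in G : x K^- x^{-1} \subset K^- ,\ x^{-1} K^+ x \subset K^+ \}
\]
contains $S = gZ$. It satisfies $KxKyK = KxyK$, because $K = K^- K^+$. We have
\[
g z_1 \, g z_2 \cdots g z_n = d \, g^n , \qquad
d = (g z_1 g^{-1}) (g^2 z_2 g^{-2}) \cdots (g^n z_n g^{-n}) .
\]
The $j$-th factor of $d$ lies in $H_j$, so the coset $H_{n-1} d$ determines $z_n$. Removing the
last factor and repeating, we see that the $m^n$ words give distinct cosets $H_0 d$. By
\eqref{eq:log} and \eqref{eq:convex}, $K_{(n)}$ centralizes every $d$.

(a) The group $K_{(n)}$ fixes the point $d g^n K$ of $G/K$, so $K d g^n K$ contains at most
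$\Delta^n$ left cosets of $K$. If another word $d' g^n$ lies in $d g^n K$, then
$d' \in d (H \cap g^n K g^{-n})$. The subgroup $H \cap K_{(n)}$ centralizes $K_0$ by \eqref{eq:log},
so it lies in $H_0$. It also centralizes $d$, so right multiplication by it fixes $H_0 d$. This
leaves at most $\Delta^n$ possibilities for $H_0 d'$. Hence $S^n$ meets at least
$m^n \Delta^{-2n}$ double cosets, and Corollary \ref{cor:cosets} gives $m \leq \Delta^2$.

(b) Suppose that $d' g^n = k \, d g^n k'$ with $k,k' \in K$. In $G/H$ the element $g^{-n} k g^n$
equals $k'^{-1}$. Applying \eqref{eq:log} in $G/H$ and then \eqref{eq:convex}, we get
$k \in K_{(n)}$. Then $d' \in d (H \cap g^n K g^{-n}) = \{ d \}$. Thus $S^n$ meets $m^n$ double
cosets, and $m = 1$.
\end{proof}

\begin{thm}\label{thm:central}
Let $G$ be a $p$-adic Lie group of type I.
\enuma{
\item $N$ centralizes every discrete normal subgroup of $G$.
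\item $[Q,N]$ is discrete. In particular $[[Q,N],N] = 1$.
}
\end{thm}
\begin{proof}
(a) A discrete normal subgroup $H$ is contained in $Q$. Take $V = \con (g)$. By Lemma
\ref{lem:index}.b and \eqref{eq:filtration} all $H_i$ coincide, so $H = Z_H (V)$.

(b) After dividing out a maximal discrete normal subgroup, we may assume that $G$ has no
nontrivial discrete normal subgroup. We must show that every $\con (g)$ centralizes $Q$. We proceed
along the upper central series of the unipotent group $\con (g)$. Let $V$ be a term such that the
previous term centralizes $Q$.

Then $V$ acts on $Q$ through an abelian quotient, so it normalizes the groups $Q_i = Z_Q (V_i)$.
For $i \geq j$ the set $Q_i / Q_j$ is finite, by Lemma \ref{lem:index}.a. The divisible group $V$
acts trivially on it. By \eqref{eq:filtration},
\[
c_z (v) := z^{-1} v z v^{-1} \in Z_Q (V) \qquad \text{for all } z \in Q ,\ v \in V .
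\]
It follows that $c_z$ is a homomorphism. Its kernel is open, so its values have finite order.
These values generate $[Q,V]$, which is normal in $QV$. Being centralized by $V$, it is
centralized by the normal closure of $V$ in $QV$, and that contains $[Q,V]$. Thus $[Q,V]$ is an
abelian torsion normal subgroup of $Q$. Its $G$-conjugates generate a torsion group, which is
discrete and normal in $G$. Hence $[Q,V] = 1$.
\end{proof}

\subsection{An algebraic cover} \

\begin{prop}\label{prop:cover}
Suppose that $G$ is compactly generated, that its discrete quotients are virtually abelian and
that $[[Q,N],N] = 1$.
\enuma{
\item $G/N$ has arbitrarily small compact open normal subgroups, with finitely generated,
virtually abelian quotients.
\item There are a standard group $\tilde N$ and a continuous surjective homomorphism
$\phi : \tilde N \to N$ with compact central kernel.
\item The conjugation action of $G$ on $N$ lifts uniquely to $\tilde N$. The lift is given by a
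continuous homomorphism $\rho : G \to \Aut (\tilde{\mf n})$ with $\rho \circ \phi = \Ad$.
}
\end{prop}
\begin{proof}
(a) By Theorem \ref{thm:Lie}.a, no element of $G$ has an eigenvalue of absolute value $<1$ on
$\mf g / \mf n$. Apply Theorem \ref{thm:Lie}.c.

(b) \emph{Step 1: a Levi factor.} By Theorem \ref{thm:alg}.a, $\Ad (N) = U_1 \rtimes S_1$, with
$S_1$ a quotient of some $\mc S (\Q_p)$. By assumption $N \cap Q$ lies in the second center of $N$.
Hence the preimage in $N$ of any unipotent subgroup of $\Ad (N)$ is nilpotent. Let $R$ be the
preimage of $U_1$, which is normal in $G$, and put $\mc L = \mc L (R)$.

The derived group of any group centralizes its second center. So the closed derived group of the
preimage of $S_1$ is a central extension of $S_1$. The universal property of $\tilde S$ gives a
continuous homomorphism $\sigma : \tilde S \to N$ which lifts $\tilde S \to S_1 \cong N/R$. With
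Lemma \ref{lem:L} we get a homomorphism of abstract groups
\[
\phi : \exp (\mc L) \rtimes \tilde S \to N .
\]
For a one-parameter subgroup $Y$ of $\tilde S$, the group $R_Y = R \cdot \sigma Y (\Q_p)$ is
closed and nilpotent. Moreover $\mc L (R_Y) = \mc L + \Q_p \, \sigma Y$, with $\mc L$ as an ideal.
Every one-parameter subgroup of $N$ lies in some $R_Y$, hence in the image of $\phi$. Therefore
that image is dense.

\emph{Step 2: $\mc L$ has finite dimension.} Put
\[
\mc L_1 = [\mc L, \mc L] + \mathrm{span} \{ s X - X : s \in \tilde S ,\ X \in \mc L \} .
\]
The group $\tilde S$ is generated by finitely many $Y$, and $Y(t) - 1$ maps $\mc L$ into
$[\mc L (R_Y), \mc L (R_Y)]$. By Lemma \ref{lem:L}.b, $\mc L_1$ has finite dimension. The group
$N_1 = \phi (\exp (\mc L_1) \rtimes \tilde S)$ is closed, since $\exp (\mc L_1) \to R$ and
$\tilde S \to N/R$ are proper. It is the derived group of the image of $\phi$. Hence it is the
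closed derived group of $N$, and it is normal in $G$.

The group $G/N$ acts on the abelian group $B = N/N_1$. By (a) it has a subgroup $H$ of finite
index which is abelian modulo a compact normal subgroup $C$. Since $\con (g) = \con (g^k)$ for
$k \geq 1$, the contraction groups $\con_B (h)$ with $h \in H$ generate a dense subgroup of $B$.
They are $H$-stable, because $h' h^n h'^{-1} \in C h^n$ for all $h' \in H$. By Theorem
\ref{thm:Lie}.a they are closed and isomorphic to vector spaces over $\Q_p$. Dividing out a
nontrivial one and using induction on $\dim B$, we see that $B$ is an iterated extension of
vector spaces. In particular it is torsion-free.

Let $X \in \mc L_0 (R)$. The elements $X(t)$ have finite order, so they lie in $N_1 \cap R$. This
group contains $\phi (\exp \mc L_1)$ with finite index, so by divisibility
$X(t) \in \phi (\exp \mc L_1)$ for all $t$. As $\phi$ has compact kernel on
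$\exp (\mc L_1 + \Q_p X)$, this forces $X \in \mc L_1$. Thus $\mc L_0 (R)$ has finite dimension,
and so has $\mc L$.

\emph{Step 3: continuity.} We use the following observation. Let $\Gamma \to G$ be a proper
homomorphism with profinite central kernel $Z$, and suppose that conjugation by each $g \in G$
lifts to an automorphism $\alpha_g$ of $\Gamma$. Then, for each one-parameter subgroup $X$ of
$\Gamma$:
\begin{equation}\label{eq:cont}
\alpha_g (X(1)) \to X(1) \quad \text{as } g \to 1 .
\end{equation}
Indeed, $\alpha_g (X(1/k))$ approaches $X(1/k) Z$. So $\alpha_g (X(1))$ approaches $X(1) Z^k$, for
every $k \geq 1$.

Applied to $U = \exp \mc L$, this shows that $G$ and $\tilde S$ act continuously on $\mc L$. The
action of $\tilde S$ agrees on all one-parameter subgroups with the algebraic representation of
$\mc S$ that has the same differential. Hence $\tilde N = U \rtimes \tilde S$ is a standard group.

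The map $\phi$ is proper with dense image, so it is surjective with compact kernel $Z$. For
$z \in Z$ and a one-parameter subgroup $X$, the image of $X(t) z X(-t)$ in $U \rtimes \mc S (\Q_p)$
is a bounded polynomial in $t$, so it is constant. Then $t \mapsto [X(t),z]$ is a homomorphism to
a finite group, so it is trivial. Thus $Z$ is central.

(c) Let $g \in G$. We already have its action on $U$. By the universal property of $\tilde S$, the
homomorphism $g \sigma g^{-1} : \tilde S \to N$ lifts to $\tilde N$. Together these maps define a
lift $\alpha_g$ of conjugation by $g$. Lifts are unique, because $\tilde N$ is generated by
divisible groups and $Z$ is profinite. So $g \mapsto \alpha_g$ is an action. Let $\rho (g)$ be the
differential of $\alpha_g$. It determines $\alpha_g$, and $\rho$ is continuous by \eqref{eq:cont}.
\end{proof}

\section{Coadjoint orbits}
\label{sec:orbits}

\subsection{Covers of algebraic groups} \

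Let $E \to \mc E (\Q_p)$ be a continuous surjection with finite kernel, where $\mc E$ is algebraic.
In this paragraph $N$ denotes the preimage of a normal algebraic subgroup, and we assume that the
finite kernel is central in $N$. The unipotent radical $U$ lifts uniquely to $N$. Fix a nontrivial
character $\psi$ of $\Q_p$.

We recall the reduction step of \cite[Chapitres II and III]{Duf}. The Kirillov map
$u \mapsto \sigma_u$ induces a homeomorphism $\mf u^* / U \to \hat U$ \cite{BoSa}. Let
$\chi_u = \psi \circ u \circ \log$, a character of $U_u$. Let $\tilde E_u \supset \tilde N_u$ be the
double covers of $E_u \supset N_u$ obtained from the metaplectic group of $\mf u / \mf u_u$. There
is a genuine representation $\omega_u$ of $\tilde E_u$ on the space of $\sigma_u$, which implements
the action on $U$ and equals $\chi_u^{-1} \sigma_u$ on $U_u$.

Let $X_u$ be the set of genuine irreducible representations of $\tilde N_u$ in which $U_u$ acts by
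$\chi_u$. Then
\begin{equation}\label{eq:Mackey}
\tau \mapsto \pi = \Ind_{N_u U}^N (\tau \otimes \omega_u \sigma_u)
\end{equation}
is an $\tilde E_u$-equivariant homeomorphism from $X_u$ onto the set of $\pi \in \hat N$ whose
restriction to $U$ is carried by the orbit $N \sigma_u$.

We say that $\pi \in \hat N$ and $\ell \in \mf n^*$ match if $\pi |_U$ is carried by $N \sigma_u$ for
$u = \ell |_{\mf u}$, and $E_\pi$ is commensurable with $N E_\ell$.

\begin{prop}\label{prop:Duflo}
\enuma{
\item $N$ has type I and the $E$-orbits in $\hat N$ are locally closed.
\item Every $\pi$ matches some $\ell$. Every $\ell$ matches some $\pi$, and one may prescribe the
character of $\pi$ on a given finite central subgroup $F$ of $N$.
\item For $\pi \in \hat N$ there are an open subgroup $E' \supset N$ of finite index in $E_\pi$ and
an abstract homomorphism $V : E' \to \mathrm U (\mc H_\pi) / \mu$ such that:
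\begin{itemize}
\item $V(e) \pi (n) V(e)^{-1} = \pi (e n e^{-1})$ for $e \in E'$ and $n \in N$;
\item $V$ agrees with $\pi$ on $N$;
\item on some compact open subgroup, $V$ lifts to a continuous representation.
\end{itemize}
}
\end{prop}
\begin{proof}
We use induction on $\dim N$ and treat one $u \in \mf u^*$ at a time. First we transfer the
assertions along \eqref{eq:Mackey}.

By Theorem \ref{thm:alg}.c the orbits of $N$ and $E$ in $\hat U$ are locally closed. So $N$ has
type I if, for all $u$, the representations of $\tilde N_u$ over $\chi_u$ have type I. The part of
$\hat N$ over $E \sigma_u$ is locally closed, and it is a homogeneous bundle over $E / N E_u$ with
fiber $X_u$. Hence $E \pi$ is locally closed if $\tilde E_u \tau$ is. Furthermore $E_\pi$ is the
product of $N$ and the image of $(\tilde E_u)_\tau$.

Suppose that $V_\tau$ satisfies (c) for $\tau$. An element $e$ of its domain acts on the induced
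space by
\[
(V(e) f)(n) = \big( V_\tau (e) \otimes \omega_u (e) \big) f (e^{-1} n e) ,
\]
normalized to be unitary. On $\tilde N_u$ this agrees with $\pi$ modulo $\mu$. Then
$V(ne) = \pi (n) V(e)$ satisfies (c) for $\pi$. For the last property, note that a continuous lift
of $V_\tau$ agrees exactly with $\tau$ on a small compact open subgroup of $\tilde N_u$.

Next, let $\ell_1 \in \mf n_u^*$ agree with $u$ on $\mf u_u$. The $\ell \in \mf n^*$ that extend both
$u$ and $\ell_1$ form an affine space under $(\mf n / (\mf u + \mf n_u))^*$. The unipotent group
$U_u$ acts on it. Its orbits are open, because $\mf u + \mf n_u$ is the annihilator of $\mf u_u$ for
the pairing $u([\cdot,\cdot])$ on $\mf u \times \mf n$. So the action is transitive, and
$(E_u)_{\ell_1} = U_u E_\ell$.

\emph{Case 1: $\dim N_u < \dim N$.} Apply the induction hypothesis to $\tilde E_u$, $\tilde N_u$ and
the finite central subgroup $F \times \{\pm 1\}$. If $\tau$ matches $\ell_1$, then $U_u$ acts in
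$\tau$ by $\chi_u$ if and only if $\ell_1$ agrees with $u$ on $\mf u_u$. The preceding remarks now
give all assertions.

\emph{Case 2: $\dim N_u = \dim N$.} Then $U_u = U$ and $\tilde N_u = M \ltimes U$, where $M$ is a
finite central extension of a reductive group. Thus $X_u$ is a closed subset of $\hat M$, and $M$
is liminal. The set $X_u$ contains representations with any prescribed character on $F$.

Let $C$ be the centralizer of $M$ in $\tilde E_u$. Then $\tilde N_u C$ has finite index in
$\tilde E_u$, for the following reasons. Levi factors are conjugate under $U$. A connected
algebraic group that normalizes a reductive group acts on it by inner automorphisms, which by
Theorem \ref{thm:alg}.c gives the claim modulo the finite kernel. Finally $M$ is topologically
finitely generated, so it has only finitely many automorphisms that are trivial modulo that kernel.

For $c \in C$ and $\tau \in X_u$ we have $\tau (c n c^{-1}) = \tau (n)$. Also $C$ fixes every $\ell$
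that extends $u$. Hence the orbits in $X_u$ are finite and closed, and both $E_\pi$ and $N E_\ell$
have finite index in $N E_u$. This settles (a) and (b).

By Schur's lemma $C \cap \tilde N_u$ acts in $\tau$ by a character $\eta$. The maximal split torus
in the center of the Levi factor is central in the Zariski closure of $C$. The valuations of the
determinants of $C$ on the weight spaces of this torus, in a faithful representation, give a
homomorphism $v : C \to \Z^r$ with open kernel. Each element of $\tilde N_u \cap \ker v$ lies in a
compact subgroup, so $\eta$ maps it to $\mu$. As $\T / \mu$ is divisible, $\eta$ modulo $\mu$ extends
to a homomorphism $\eta' : C \to \T / \mu$ that factors through $v$. Then
$V_\tau (nc) = \tau (n) \eta'(c)$ satisfies (c). For small $n$ and $c$ its continuous lift is
$nc \mapsto \tau (n)$.
\end{proof}

\subsection{The type I criterion} \

Let $G$, $N$, $\tilde N = U \rtimes \tilde S$ and $\rho$ be as in Proposition \ref{prop:cover}.
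Put $H = G/N$ and $A = \Aut (\tilde{\mf n})$. We regard $\hat N$ as a closed subset of the dual of
$\tilde N$, and we apply Proposition \ref{prop:Duflo} to $\tilde N \subset \tilde N \rtimes A$.

If $\pi$ and $\ell$ match, then $A_\pi$ is commensurable with $\rho (N) A_\ell$. By Theorem
\ref{thm:alg}.c the latter group has finite index in the group $B$ of $\Q_p$-points of an algebraic
subgroup, which contains all inner automorphisms.

\begin{lem}\label{lem:orbits}
All $G$-orbits in $\hat N$ are locally closed if and only if all $G$-orbits in $\tilde{\mf n}^*$ are.
\end{lem}
\begin{proof}
Let $B_1 \subset B_2$ be closed subgroups of $A$, of finite index in one another. Then $\rho (G) B_1$
is locally closed in $A$ if and only if $\rho (G) B_2$ is. Indeed, the second set is an orbit of
$G \times B_2$ and a finite union of translates of the first. If the first is locally closed, this
orbit has interior in its closure, so it is open there. Conversely, in a locally closed orbit of
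$G \times B_2$ the orbits of $G \times B_1$ are open.

The orbits $A \pi \cong A / A_\pi$ and $A \ell \cong A / A_\ell$ are locally closed. So for matching
$\pi$ and $\ell$, either all or none of the sets $G \pi$, $G \ell$ and $\rho (G) B$ are locally
closed.

Every $\pi$ matches some $\ell$. Conversely, let $\ell$ be given. The center of $\tilde N$ is the
product of a vector subgroup of $U$ and a finite group $F$. So $\ker \phi \subset Z_0 \times F$, with
$Z_0 \subset U$ compact and central. Multiplying $\ell$ by a power of $p$ does not affect the
topology of its orbit, so we may assume that $\psi \circ \ell \circ \log$ is trivial on $Z_0$. Then
$\ell$ matches a representation that is trivial on $Z_0 \times F$, and that one lies in $\hat N$.
\end{proof}

The next lemma explains why there is no rationality condition.

\begin{lem}\label{lem:obstruction}
For every $\pi \in \hat N$, the Mackey extension $\tilde H_\pi$ of $H_\pi$ by $\T$ has type I.
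\end{lem}
\begin{proof}
The group $\tilde H_\pi$ consists of the pairs $(g,W)$, with $g \in G_\pi$ and $W$ a unitary that
implements $g$ on $\pi (N)$, modulo the pairs $(n, \pi (n))$. We may replace $G_\pi$ by an open
subgroup of finite index that contains $N$. So we assume that the map $V$ from Proposition
\ref{prop:Duflo}.c is defined on $\rho (G_\pi)$.

On $N$, the maps $V \circ \rho$ and $\pi$ differ by a homomorphism to $\T / \mu$ with open kernel.
It is trivial, because $\T / \mu$ is torsion-free and $N$ is generated by compact subgroups. Thus
$V \circ \rho$ splits $\tilde H_\pi / \mu \to H_\pi$. On a small compact open subgroup this splitting
lifts to a continuous homomorphism $s$ to $\tilde H_\pi$.

The closed subgroup $H_\pi$ of $H$ inherits the properties in Proposition \ref{prop:cover}.a.
Conjugation by an element of $H_\pi$ changes $s$ by a continuous character, which has open kernel.
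Applying this to finitely many generators modulo a compact open subgroup, we see that $s(K)$ is
normal in $\tilde H_\pi$ for all sufficiently small compact open normal subgroups $K$ of $H_\pi$.
Every factor representation has nonzero vectors fixed by some $s(K)$, so it is trivial on that
group.

Now $\tilde H_\pi / s(K)$ is a central extension of the finitely generated, virtually abelian group
$H_\pi / K$ by $\T$, and it splits modulo $\mu$. On an abelian subgroup of finite index in
$H_\pi / K$ the commutator pairing therefore takes values in $\mu$. It vanishes on a further
subgroup of finite index. Hence $\tilde H_\pi / s(K)$ is virtually abelian, and has type I.
\end{proof}

For general groups, type I does not force the orbits in the dual of a normal subgroup to be
locally closed. In our situation it does.

\begin{lem}\label{lem:necessary}
If $G$ has type I, then all $G$-orbits in $\hat N$ are locally closed.
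\end{lem}
\begin{proof}
Suppose that $G \pi$ is not locally closed. Passing to a subgroup of finite index, we may assume
that $H$ is abelian modulo a compact open normal subgroup $K$.

\emph{Step 1: a compact invariant set.} Let $B$ be attached to $\pi$ as above. By Chevalley's
theorem it is the stabilizer of a point $x \in \mathbb P (W)$, for an algebraic representation $W$
of $A$ on which the inner automorphisms act trivially. Then $H$ acts on $W$. By the proof of Lemma
\ref{lem:orbits}, $Hx$ is not locally closed.

For $h \in H$, the decomposition of $W$ by the absolute values of the eigenvalues of $h$ is
$H$-stable. Indeed, it is determined by the growth of $\norm{h^n w}$ for $n \to \pm \infty$, and
$h' h^n h'^{-1} \in K h^n$. Using finitely many generators of $H/K$ we get $W = \bigoplus_j W_j$,
homomorphisms $\lambda_j : H \to \R_{>0}$ with discrete image, and a constant $C$ such that
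\[
C^{-1} \lambda_j (h) \norm{w} \leq \norm{h w} \leq C \lambda_j (h) \norm{w}
\qquad \text{for } h \in H ,\ w \in W_j .
\]
Here we used that a $p$-adic matrix has bounded powers if its eigenvalues have absolute value $1$.

Let $J$ be the set of $j$ for which $x$ has a nonzero component in $W_j$. Let $H^0$ be the open
subgroup of $H$ on which the $\lambda_j$ with $j \in J$ coincide. The elements $h$ for which $hx$
is close to $x$ lie in finitely many cosets of $H^0$. Since $Hx$ is not locally closed, $H^0 x$ is
not compact.

The group $H^0$ acts on $\mathbb P (\bigoplus_{j \in J} W_j)$ through a relatively compact group.
Hence $Y_0 = \overline{H^0 x}$ is compact, and every $H^0$-orbit in it is dense. So $Y_0$ cannot
meet the boundary of the algebraic orbit of $x$, and Theorem \ref{thm:alg}.c gives $Y_0 \subset Ax$.
No $H^0$-orbit in $Y_0$ is compact.

The spaces $Ax = A/B$ and $A \pi = A / A_\pi$ have a common finite covering. It follows that the
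closure $Y$ of $H^0 \pi$ in $A \pi$ is a compact subset of $\hat N$ without compact $H^0$-orbits.

\emph{Step 2: a finite orbit.} The preimage $G^0$ of $H^0$ is open in $G$, so it has type I. The
subquotient of $C^*(\tilde N)$ with spectrum $A \pi$ is induced from the algebra $\mc K$ of compact
operators on $\mc H_\pi$. As $A \to A / A_\pi$ has continuous sections, the subquotient of $C^*(N)$
with spectrum $Y$ is $C(Y, \mc K)$. All spaces involved are totally disconnected, so we can also
choose a continuous section $H^0 \to G^0$ and continuous families of unitaries that implement the
action. The corresponding subquotient of $C^*(G^0)$ then takes the form
\[
\mc K \otimes \mc C , \qquad \mc C = C(Y) \rtimes_\omega H^0 ,
\]
for a continuous normalized cocycle $\omega : H^0 \times H^0 \to C(Y,\T)$. Thus $\mc C$ has type I.
Let $u_h$ be its canonical unitary multipliers.

On a small compact open normal subgroup $K'$ of $H^0$, the cocycle $\omega$ is uniformly close
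to $1$. Averaging its logarithm shows that it is a coboundary there. So we may assume that $u$ is a
representation on $K'$. Let $h$ run through a finite set that generates $H^0$ modulo $K'$.
Conjugation by $u_h$ changes this representation by a continuous $1$-cocycle with values in
$C(Y,\T)$. By the same averaging, these cocycles are coboundaries on a smaller compact open normal
subgroup $K''$. After multiplication by unitaries in $C(Y)$, the $u_h$ therefore commute with the
nonzero projection
\[
e = \int_{K''} u_k \, \mathrm dk \in \mc C \qquad (\text{with } \mathrm{vol}\, K'' = 1) .
\]
So do the $u_k$ with $k \in K'$.

The algebra $e \mc C e$ is unital and of type I, so it has a nonzero finite dimensional
representation. The spectrum of $C(Y/K'')$ in that representation is finite, nonempty and stable
under $H^0$. Its preimage in $Y$ is a finite union of $K''$-orbits, so it contains a compact
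$H^0$-orbit. This contradicts Step 1.
\end{proof}

\begin{thm}\label{thm:main}
A compactly generated $p$-adic Lie group $G$ has type I if and only if
\begin{enumerate}[\textup{(}i\textup{)}]
\item every discrete quotient of $G$ is virtually abelian,
\item $[[Q,N],N] = 1$,
\item all $G$-orbits in $\tilde{\mf n}^*$ are locally closed, with $\tilde N$ as in Proposition
\ref{prop:cover}.
\end{enumerate}
\end{thm}
\begin{proof}
If $G$ has type I, then (i) holds by Thoma's theorem and (ii) by Theorem \ref{thm:central}. So
Proposition \ref{prop:cover} applies, and (iii) follows from Lemmas \ref{lem:necessary} and
\ref{lem:orbits}.

Conversely, assume (i)--(iii). Then $N$ has type I by Propositions \ref{prop:cover} and
\ref{prop:Duflo}.a. The orbits in $\hat N$ are locally closed by Lemma \ref{lem:orbits}, and the
Mackey extensions have type I by Lemma \ref{lem:obstruction}. Hence $G$ has type I.
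\end{proof}

\begin{cor}\label{cor:linear}
Let $G$ be a compactly generated $p$-adic Lie group with a continuous injective homomorphism to
$GL_n (\Q_p)$. It has type I if and only if its discrete quotients are virtually abelian and its
orbits in $\mf n^*$ are locally closed.
\end{cor}
\begin{proof}
By Theorem \ref{thm:alg}.a, the one-parameter subgroups of $G$ are determined by their derivatives.
Hence $Q$ centralizes $N$. Also $\mc L_0 (R) = 0$ in the proof of Proposition \ref{prop:cover}, so
$\tilde{\mf n} = \mf n$.
\end{proof}

\begin{ex}\label{ex:1}
Let $a \in \Z_p^\times$.
\enuma{
\item Let $\Z^2$ act on $\Q_p$ by multiplication with $p$ and $a$. By Corollary \ref{cor:linear},
$\Q_p \rtimes \Z^2$ has type I if and only if $a$ is a root of unity. This is a $p$-adic version of
the Mautner group.
\item Let $N$ be the quotient of the Heisenberg group over $\Q_p$ by the subgroup $\Z_p$ of its
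center. Let $\Z$ act by $(x,y,z) \mapsto (px, p^{-1} a y, a z)$, and put $G = N \rtimes \Z$. Then
$Q = N$, so (ii) holds although $[Q,N] \neq 1$. The orbits in $\mf n^* = \Q_p^2$ are locally closed
for every $a$. But $\tilde{\mf n}$ is the Heisenberg algebra, and $G$ has type I if and only if $a$
is a root of unity. Thus $\tilde{\mf n}$ cannot be replaced by $\mf n$.
\item Let $D$ be the group of finitely supported $\Z / 2\Z$-valued functions on the vertices of the
tree of $SL_2 (\Q_p)$, and put $G = D \rtimes SL_2 (\Q_p)$. Its discrete quotients are finite and its
orbits in $\mf g^*$ are locally closed. Condition (ii) fails, so $G$ does not have type I.
}
\end{ex}

\end{document}
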